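\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\HH}{\mathbb{H}^n}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\epsilon}{\varepsilon}

\title{Scalar curvature and hypersurfaces of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that in every dimension $n\geq3$, a metric with scalar curvature at least $-n(n-1)$ on a closed hyperbolic manifold cannot make hypersurfaces smaller, on average, than the hyperbolic metric does. In particular, we prove Gromov's conjecture on the average area ratio for arbitrary smooth maps and extend it to all dimensions. The proof uses neither the Ricci flow nor spinors.
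\end{abstract}

A lower bound on scalar curvature is a statement about very small balls, and it is an old problem to find out what it implies in the large. Closed hyperbolic manifolds $(N^n,g_0)$ are the basic test case. When $n=3$, G. Perelman's work shows that a metric with $R_g\geq-6$ has at least the hyperbolic volume \cite{KL08}, as R. Schoen had predicted in every dimension \cite{Sch89}. I. Agol, P. Storm and W. Thurston conjectured that such a metric also has volume entropy at most $2$, so that curves cannot be made much shorter \cite{AST07}. D. Kazaras, A. Song and K. Xu disproved this by shrinking the metric along a closed geodesic \cite{KSX}.

Between lengths and volume lie the areas of hypersurfaces. Let $\nu$ be the invariant measure on the space of totally geodesic hyperplanes $P\subset\HH$, normalized so that $\int\Area(P\cap U)\,d\nu=\Vol(U)$. Let $f:(M^n,g)\to(N^n,g_0)$ be a smooth map of closed manifolds, lifted to the universal covers, and let $\mathcal D\subset\widetilde M$ be a fundamental domain. The \emph{average area ratio} of $f$ is
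\begin{equation}\label{defarea}
\Area(f)=\frac1{\Vol(N,g_0)}\int\Area_g\big(\mathcal D\cap f^{-1}(P)\big)\,d\nu(P).
\end{equation}
It equals $|\deg f|$ for a Riemannian covering. In dimension $3$, M. Gromov showed that $R_g\geq-6$ implies $\Area(f)\geq\frac13|\deg f|$, and he conjectured the sharp bound \cite{Gro91}:

\begin{conj}\label{gromov}
If $n=3$ and $R_g\geq-6$, then $\Area(f)\geq|\deg f|$.
\end{conj}

B. Lowe and A. Neves proved this for local diffeomorphisms, using the Ricci flow with surgery and the Gauss--Bonnet formula on minimal surfaces \cite{LN21}. Both tools are special to dimension $3$.

\vspace{12pt}

The goal of this paper is to prove the conjecture for all maps and in all dimensions, together with a version in which each hypersurface may minimize its area separately. Call a sequence of closed immersed hypersurfaces $\Sigma_i\subset(N,g_0)$ \emph{equidistributed} if their second fundamental forms tend to $0$ uniformly and their normalized area measures, lifted to the bundle of tangent hyperplanes, converge weakly to the invariant probability measure. Write $A_g(\Sigma)$ for the infimum of the $g$-area in the homotopy class of $\Sigma$.

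\begin{theorem}\label{main}
Let $(N,g_0)$ be a closed oriented hyperbolic manifold of dimension $n\geq3$.

(A) If $(M,g)$ is a closed connected oriented $n$-manifold with $R_g\geq-n(n-1)$, then every smooth map $f:M\to N$ satisfies $\Area(f)\geq|\deg f|$.

(B) If $g$ is a metric on $N$ with $R_g\geq-n(n-1)$, then every equidistributed sequence satisfies
\[\liminf_{i\to\infty}\frac{A_g(\Sigma_i)}{\Area_{g_0}(\Sigma_i)}\geq1.\]
\end{theorem}

Both bounds are attained by $g_0$. Any sequence of distinct closed totally geodesic hypersurfaces is equidistributed \cite{MS95,BFMS21}, and such sequences exist in every dimension. For these hypersurfaces, (B) says that for each $\epsilon>0$ and all $L$,
\[\#\{\Sigma:\ A_g(\Sigma)\leq L\}\ \leq\ \#\{\Sigma:\ \Area_{g_0}(\Sigma)\leq(1+\epsilon)L\}+C(g,\epsilon).\]
Thus the growth comparison that fails for curves holds in codimension one.

The theorem comes from a sharp lower bound for energies of maps. Let $\|A\|_1$ denote the sum of the singular values of a linear map $A$.

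\begin{theorem}\label{energy}
In the setting of Theorem \ref{main}(A), for every $q\in[1,n]$,
\[\int_M\Big(\frac{\|df\|_1}{n}\Big)^q\,dv_g\ \geq\ |\deg f|\,\Vol(N,g_0).\]
In particular $\int_M|df|^2\,dv_g\geq n\,|\deg f|\Vol(N,g_0)$.
\end{theorem}

The case $q=n$ is elementary and holds for all metrics. For $q<n$ the curvature bound is essential, as scaling shows.

\vspace{12pt}

\textbf{Overview of proof:}
Ideally, we would deform $f$ to a map $F$ whose polar decomposition $dF=SO$ satisfies $\dv(wO)=0$, where $w=(\det S)^{(n-1)/n}$. Such a map minimizes $\int w\|dF\|_1$, so Theorem \ref{energy} would follow from $w\leq1$. We do not know that $F$ exists, but in Section \ref{frames} we construct a weak substitute. We then test its equation against gradients of convex functions on $\HH$, which are produced in Section \ref{convex} by solving a Monge--Amp\`ere equation. The outcome is a logarithmic Sobolev inequality for the weight $w$, with the Euclidean constant and an extra positive term coming from the curvature of $\HH$. In Section \ref{ineq} we apply it to small Gaussians on $M$. Their second order expansion sees only the scalar curvature of $g$, and gives $\Delta w\geq n(w-1)$ in the limit. Hence $w\leq1$. In Section \ref{areas} we deduce Theorem \ref{main}. For part (B), a family of hypersurfaces is turned into a map by a barycenter construction in which each hypersurface acts as a wall.

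\vspace{1em}

\textbf{Related work and questions:}
The closest earlier work is \cite{LN21}, which treats the three-dimensional case of these area comparisons and the minimal surface entropy of D. Calegari, F. C. Marques and A. Neves \cite{CMN22}. For cusped $3$-manifolds see \cite{JV25}. In higher dimensions, R. Jiang proved a version of Conjecture \ref{gromov} for two-dimensional planes and metrics near $g_0$ \cite{Jia}. X. Wang and B. Zhu study the volume entropy near $g_0$ \cite{WZ26}, and a bound for the simplicial volume in terms of scalar curvature, with a dimensional constant, is obtained in \cite{OAI26}.

Several ideas below are borrowed. The energy $\int\|df\|_1$ was studied on surfaces by S. Trapani and G. Valli \cite{TV95}. Testing a positive symmetric tensor with controlled divergence against the solution of a Monge--Amp\`ere equation is the method of D. Serre in $\R^n$ \cite{Ser18}. Its logarithmic form follows D. Cordero-Erausquin \cite{CE02}, and the quantity that appears is a relative of Perelman's $\mathcal W$-functional \cite{Per02}. The barycenter map is modelled on that of G. Besson, G. Courtois and S. Gallot \cite{BCG95}.

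We do not characterize the case of equality, and we do not know what happens for submanifolds of dimension $2\leq k\leq n-2$. The question of B. Lowe recorded in \cite{KSX}, whether the entropy bound holds for negatively curved $3$-manifolds, is also not settled here.

\section{Balanced frames}\label{frames}

Until the end of Section \ref{ineq}, $f:M\to N$ is a smooth map of nonzero degree, and $p=2n$. We lift maps to equivariant maps $\widetilde M\to\HH$ without changing notation. For a linear map $A$ we write $\|A\|$ for the operator norm, $|A|$ for the Hilbert--Schmidt norm, and $J(A)=|\det A|$.

\begin{theorem}\label{thm:frame}
There is a constant $C$ with the following property. For each $\eta\in(0,1)$ there exist a map $F\in W^{1,p}(M,N)$, integrable functions $\mu,\omega\geq0$, and, on $\{\mu>0\}$, measurable fields of linear maps $O:T_xM\to T_{F(x)}N$ and of positive definite symmetric endomorphisms $S$ of $T_{F(x)}N$, such that, with $w=\mu^{(n-1)/n}$:

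(i) $\|O\|\leq1$ and $\det S\geq\mu$ on $\{\mu>0\}$, and $J(dF)\leq\mu$ almost everywhere,

(ii) $|\deg f|\Vol(N)\leq\int\mu\leq C$, $\ \int\omega\leq C\eta^{1/p}$, and $\ n\int\mu\leq\int(w+\omega)\|df\|_1$,

(iii) for every smooth convex $\phi:\HH\to\R$ and every $\chi\in C_c^\infty(\widetilde M)$ with $\chi\geq0$,
\[\int\chi w\,\langle S,\nabla^2\phi(F)\rangle\leq-\int w\,\langle\nabla\phi(F),O\nabla\chi\rangle+\int\omega\,|\nabla\chi|\,|\nabla\phi(F)|.\]
\end{theorem}

\noindent\textbf{Proof overview:} We add a small $p$-Laplacian to the equation $\dv(wO)=0$ and solve it on finite element spaces by Brouwer's theorem. The equation is not monotone, so we cannot pass to the limit in it. However, properties (i)--(iii) are convex conditions and survive weak convergence.

\begin{proof}
If $J(A)>0$, write $A=(AA^T)^{1/2}O(A)$ with $O(A)$ an isometry, and set $\sigma_0(A)=J(A)^{(n-1)/n}O(A)$. If $J(A)=0$, set $\sigma_0(A)=0$. Then $\sigma_0$ is continuous, and $\sigma_0(A)A^T$ is symmetric and nonnegative with determinant $J(A)^n$. Put $\sigma(A)=\sigma_0(A)+\eta|A|^{p-2}A$. Then
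\begin{equation}\label{stress}
\sigma A^T\geq0,\qquad\tr(\sigma A^T)\geq nJ+\eta|A|^p,\qquad\|\sigma\|\leq J^{\frac{n-1}n}+\eta|A|^{p-1}.
\end{equation}

For Lipschitz sections $X,Y$ of $E=f^*TN$, let $F_X=\exp_fX$ and
\[\Lambda_X(Y)=\int_M\langle\sigma(dF_X),\nabla V\rangle,\qquad V=\frac d{ds}\Big|_{s=0}F_{X+sY}.\]
Take $Y=X$. For $e\in T_xM$, the field $s\mapsto dF_{sX}(e)$ is a Jacobi field along a geodesic of length $\ell=|X(x)|$. Solving the Jacobi equation gives $\nabla V=D_1\,dF_X-D_0\,df$. Here, up to parallel transport, $D_1$ and $D_0$ are the identity in the direction of the geodesic, and are $\ell\coth\ell$ and $\ell/\sinh\ell$ in the orthogonal directions. So $D_1\geq1$ and $\|D_0\|\leq1$. By \eqref{stress}, the inequality $\Lambda_X(X)\leq0$ implies
\begin{equation}\label{apriori}
\int\big(nJ(dF_X)+\eta|dF_X|^p\big)\leq\int\big(J(dF_X)^{\frac{n-1}n}+\eta|dF_X|^{p-1}\big)\|df\|_1 .
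\end{equation}
Young's inequality then gives, with $C$ independent of $\eta$,
\begin{equation}\label{apriori2}
\int\big(J(dF_X)+\eta|dF_X|^p\big)\leq C.
\end{equation}
This bounds $X$ in $W^{1,p}$ in terms of $\eta$. Indeed, by Morrey's inequality, each element of a finite generating set of $f_*\pi_1M$ moves the point $F_X(x_0)\in\HH$ by a bounded amount. This group has finite index in $\pi_1N$, so it fixes no point at infinity, and $F_X(x_0)$ stays in a compact set. Hence $\sup|X|$ is bounded, and then $|\nabla X|\leq C_\eta(1+|dF_X|)$.

Embed $E$ in a trivial bundle $M\times\R^k$, with orthogonal projection $\Pi$ onto $E$. Fix a smooth triangulation of $M$, and take subdivisions of mesh $h\to0$ with uniformly nondegenerate simplices. For a continuous section $Y$, let $I_hY$ be the image under $\Pi$ of the piecewise affine interpolant of its values at the vertices. Let $\mathcal V_h$ be the range of $I_h$. The map $X\mapsto\Lambda_X|_{\mathcal V_h}$ is continuous on the finite dimensional space $\mathcal V_h$, and $\Lambda_X(X)>0$ on a large sphere. By Brouwer's theorem, there is $X_h\in\mathcal V_h$ with $\Lambda_{X_h}=0$ on $\mathcal V_h$.

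The sections $X_h$ satisfy \eqref{apriori} and \eqref{apriori2}, and are bounded in $W^{1,p}$. A standard interpolation estimate, proved at the end of this section, shows that for each smooth fiber-preserving map $\Psi:E\to E$,
\begin{equation}\label{comm}
\Psi(X_h)-I_h\Psi(X_h)\to0\quad\text{in }W^{1,p}.
\end{equation}
Write $F_h=F_{X_h}$ and $\sigma_h=\sigma(dF_h)$. As $\sigma_h$ is bounded in $L^{p/(p-1)}$, we get $\Lambda_{X_h}(\Psi(X_h))\to0$. Given $\chi$ and $\phi$, summing $\chi\nabla\phi(F_X)$ over the sheets of $\widetilde M$ defines a vector field along $F_X$. Since $d\exp$ is invertible, it is the variation field of a section of the form $\Psi(X)$. Therefore
\begin{equation}\label{weak}
\int_{\widetilde M}\Big(\langle\nabla\phi(F_h),\sigma_h\nabla\chi\rangle+\chi\,\langle\sigma_hdF_h^T,\nabla^2\phi(F_h)\rangle\Big)\to0.
\end{equation}

Pass to a subsequence with $F_h\to F$ uniformly and weakly in $W^{1,p}$. Identify $T_{F_h}N$ with $T_FN$ by parallel transport. The following quantities are bounded in $L^r$ for some $r>1$, so we may assume that they converge weakly:
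\[J(dF_h)\rightharpoonup\mu,\quad\sigma_0(dF_h)\rightharpoonup\bar\sigma,\quad\sigma_0(dF_h)dF_h^T\rightharpoonup\Theta,\quad\eta|dF_h|^{p-1}\rightharpoonup\omega.\]
The functions $t^{(n-1)/n}$ and $\det^{1/n}$ are concave. So every weak limit of $J(dF_h)^{(n-1)/n}$ is at most $w$, and $\|\bar\sigma\|\leq w$ and $\det\Theta\geq\mu^n$. The Jacobian is weakly continuous in $W^{1,p}$, so $J(dF)\leq\mu$. Setting $O=\bar\sigma/w$ and $S=\Theta/w$ gives (i).

The lower bound in (ii) holds because $F_h$ is homotopic to $f$. The other statements in (ii) follow from \eqref{apriori}, \eqref{apriori2} and H\"older's inequality. Finally, (iii) is the limit of \eqref{weak}, after discarding the nonnegative term $\eta\chi|dF_h|^{p-2}\langle dF_hdF_h^T,\nabla^2\phi\rangle$.
\end{proof}

It remains to check the interpolation estimate, which is the discrete commutator property of \cite{Ber99}.

\begin{proof}[Proof of \eqref{comm}]
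Work on one simplex, in the coordinates of the fixed triangulation. If a function $u$ vanishes at the vertices, then $|u|+|du|\leq Ch\sup|D^2u|$. Write $X_h=\Pi Y$, where $Y$ is affine and agrees with $X_h$ at the vertices, so that $|Y|\leq C$. Taking $u=X_h-Y$, whose second derivatives are at most $C(1+|dY|)$, we find $|dY|\leq C(1+|dX_h|)$ for small $h$. Thus $dY$ is bounded in $L^p(M)$. As it is constant on the simplex, $h|dY|\leq Ch^{1-n/p}$. The second derivatives of $\Psi(\Pi Y)$ are at most $C(1+|dY|)^2$. Hence this function differs from its affine interpolant, together with first derivatives, by at most $Ch^{1-n/p}(1+|dY|)$. Applying $\Pi$ gives \eqref{comm}.
\end{proof}

\section{Convex functions on hyperbolic space}\label{convex}

We now construct the test functions for Theorem \ref{thm:frame}(iii). For a positive definite symmetric $C$, define the quadratic form
\[Q_C(v)=(\tr C)\langle Cv,v\rangle-|Cv|^2=\sum_j\big\langle(\Lambda^2C)(v\wedge e_j),v\wedge e_j\big\rangle,\]
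where $e_j$ is an orthonormal basis. The second expression shows that $Q_C\geq0$ and that $Q_C$ increases with $C$. If $c_i$ are the eigenvalues of $C$, then
\begin{equation}\label{amgm}
\tr Q_C=\sum_{i\neq j}c_ic_j\geq n(n-1)(\det C)^{2/n}.
\end{equation}
For $K\in[1,\infty]$, set $\theta_K(a)=\int_a^Ke^{-r^2/2}r^{n-1}dr$ if $a\leq K$, and $\theta_K(a)=0$ otherwise. Let
\[\kappa_K(a)=e^{a^2/2}a^{-n}\theta_K(a),\qquad Z_K=|S^{n-1}|\,\theta_K(0).\]
Thus $Z_K\uparrow(2\pi)^{n/2}$ as $K\to\infty$. When $\phi$ is strictly convex, we abbreviate
\[a=|\nabla\phi|,\qquad B=\nabla^2\phi,\qquad\Upsilon=\kappa_K(a)\,Q_{B^{-1}}(\nabla\phi)\geq0.\]

The curvature of $\HH$ enters through the next identity, a form of the Gauss--Bonnet formula. In $\R^n$ the term $\Upsilon$ would be absent.

\begin{lemma}\label{GB}
Let $\phi$ be smooth on a closed ball in $\HH$, with $B>0$, with an interior minimum, and with $a>K$ on the boundary. Then
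\[\int_{\{a<K\}}e^{-a^2/2}\det B\,(1-\Upsilon)=Z_K.\]
\end{lemma}

\begin{proof}
Let $C=B^{-1}$ and $T=(\det B)\,C$. In curvature $-1$ we have $\nabla_iB_{kl}-\nabla_lB_{ki}=\phi_i\delta_{kl}-\phi_l\delta_{ki}$. Hence
\[\nabla_iT_{ij}=(\det B)\,C_{kl}C_{ij}(\nabla_iB_{kl}-\nabla_lB_{ki})=(\det B)\big((\tr C)C\nabla\phi-C^2\nabla\phi\big)_j.\]
Also $\langle T,B\rangle=n\det B$ and $\langle T\nabla\phi,\nabla a\rangle=a\det B$. It follows that, on $\{0<a<K\}$,
\[\dv\big(\theta_K(a)a^{-n}\,T\nabla\phi\big)=e^{-a^2/2}\det B\,(\Upsilon-1).\]
This vector field vanishes where $a\geq K$. Its outward flux through a small sphere around the minimum tends to $\theta_K(0)|S^{n-1}|$, because $\nabla\phi/a$ has degree one there. The divergence theorem gives the result.
\end{proof}

We use the following case of a theorem of B. Guan \cite[Section 5]{Gua98}.

\begin{theorem}\label{guan}
Let $\Omega$ be a compact smooth domain in a Riemannian manifold. Let $\psi(x,u,\xi)>0$ be smooth and nondecreasing in $u$, with $\psi^{1/n}$ convex in $\xi\in T_x\Omega$. Suppose that $\underline\phi\in C^\infty(\Omega)$ satisfies $\nabla^2\underline\phi>0$ and $\det\nabla^2\underline\phi\geq\psi(x,\underline\phi,\nabla\underline\phi)$. Then there is $\phi\in C^\infty(\Omega)$ with $\nabla^2\phi>0$ and $\det\nabla^2\phi=\psi(x,\phi,\nabla\phi)$, such that $\phi\geq\underline\phi$, with equality on $\partial\Omega$.
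\end{theorem}

\begin{prop}\label{test}
Let $\varrho$ be a smooth compactly supported probability density on $\HH$, let $1\leq K<\infty$, and let $\delta>0$. There exist a convex $2K$-Lipschitz function $\phi$ on $\HH$, an open set $G$ on which $\phi$ is smooth with $B>0$, and a constant $c>0$, such that
\[\int_G\varrho\geq1-\delta,\qquad\det B\geq c\,\varrho\,e^{a^2/2}\ \text{ on }G,\qquad\log c\geq\log Z_K+\int_G\varrho\,\Upsilon-\delta.\]
\end{prop}

\begin{proof}
Choose concentric closed balls with $\operatorname{supp}\varrho\subset\Omega'\subset\operatorname{int}\Omega$, and let $r_0$ be the radius of $\Omega$. Fix a smooth convex nondecreasing function $b$ that vanishes on $(-\infty,K^2]$ and is positive beyond. We choose a small $\alpha>0$, then a large $L$, then a large $j$, and solve
\begin{equation}\label{MA}
\det B=e^{\alpha\phi}\varrho\,e^{a^2/2+jb(a^2)}+\alpha\ \text{ in }\Omega,\qquad\phi=L\ \text{ on }\partial\Omega.
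\end{equation}
The right side satisfies the hypotheses of Theorem \ref{guan}. For a subsolution, start with $\cosh r/\sinh r_0$, where $r$ is the distance to the center. Add a steep convex increasing function of $r$ that vanishes on $\Omega'$, and subtract a constant so that the boundary value is $L$. The resulting $\underline\phi$ has Hessian at least $1/\sinh r_0$. On $\Omega'$ it has gradient at most $1$, and it is as negative as we wish. So for $2\alpha\leq\sinh^{-n}r_0$ it is a subsolution for every $j$, and \eqref{MA} has a solution with $\underline\phi\leq\phi\leq L$.

We claim that $L-\min\phi>4r_0K$ when $L$ is large, independently of $j$. Otherwise $\Delta\phi\geq n(\det B)^{1/n}\geq n\,e^{\alpha(L-4r_0K)/n}\varrho^{1/n}$. But for a fixed cutoff function $\zeta\geq0$ equal to $1$ on $\Omega'$, the integral $\int\zeta\Delta\phi=\int(\phi-L)\Delta\zeta$ would be bounded independently of $L$. This is a contradiction. Fix such an $L$. By convexity, $a>2K$ on $\partial\Omega$.

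Let $G=\{a<2K\}$ and $c=e^{\alpha\min\phi}$. The bound on $\det B$ is clear. Since $\partial_r\phi\leq\partial_r\underline\phi$ on $\partial\Omega$, the integral $\int_\Omega\Delta\phi$ is bounded independently of $j$. By \eqref{MA}, $\int_{\Omega\setminus G}\varrho^{1/n}\leq Ce^{-jb(4K^2)/n}$. So $\int_G\varrho\geq1-\delta$ for large $j$.

On $\{a<K\}$, convexity gives $\phi\leq\min\phi+2r_0K$, and therefore
\[c\varrho\leq e^{-a^2/2}\det B\leq c\,e^{2r_0K\alpha}\varrho+\alpha.\]
Lemma \ref{GB} yields $c\big(e^{2r_0K\alpha}-\int_G\varrho\Upsilon\big)\geq Z_K-\alpha\Vol(\Omega)$. As $\log t\leq t-1$, the bound on $\log c$ follows if $\alpha$ was chosen small enough. Finally, replace $\phi$ by $z\mapsto\min_{z'\in\Omega}\big(\phi(z')+2Kd(z,z')\big)$. This function is convex and $2K$-Lipschitz on $\HH$, and it agrees with $\phi$ on $G$.
\end{proof}

\section{The energy inequality}\label{ineq}

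In this section we prove Theorem \ref{energy}. Let $F,\mu,w,\omega,O,S$ be given by Theorem \ref{thm:frame}. Choose measurably an isometry $U:T_xM\to T_{F(x)}N$ with $O=U(O^TO)^{1/2}$. Since $\|O\|\leq1$,
\begin{equation}\label{polar}
|Uv-Ov|^2\leq|v|^2-|Ov|^2.
\end{equation}

Let $\gamma$ be the standard Gaussian measure on $\R^n$. Integrating by parts, we get
\[\int\kappa_\infty(|v|)|v|^2d\gamma=\frac1{\theta_\infty(0)}\int_0^\infty a\,\theta_\infty(a)\,da=\frac n2.\]
Fix $\epsilon\in(0,1)$. Choose a continuous function $\kappa\geq0$, compactly supported in $(0,\infty)$, with $\kappa\leq\kappa_K$ for all large $K$ and $\int\kappa(|v|)|v|^2d\gamma\geq(1-\epsilon)\frac n2$. By \eqref{amgm} and Theorem \ref{thm:frame}(i), there is $\lambda(x)\in(0,1]$ such that $\lambda Q_S$ has trace $n(n-1)\min\{\mu^{2/n},2\}$. Put
\[\Gamma_x(\Xi)=\kappa(|\Xi|)\,\lambda(x)\,Q_{S(x)}(\Xi).\]
These functions are bounded and equicontinuous, uniformly in $x$ and $\eta$, and
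\begin{equation}\label{meangain}
\int\Gamma_x\,d\gamma\geq(1-\epsilon)\frac{n(n-1)}2\min\{\mu^{2/n},2\}.
\end{equation}

\subsection{A logarithmic Sobolev inequality with a gain}

The term $\Upsilon$ involves the unknown function $\phi$. The next lemma replaces it by $\Gamma$, at the cost of the deficit in two elementary inequalities.

\begin{lemma}\label{pointwise}
There is $\tau_0>0$, depending only on $n,\epsilon,\kappa$, such that the following holds for $0<\tau<\tau_0$. Let $\mu(x)>0$, $v\in T_xM$ and $\Xi\in T_{F(x)}N$, and let $B$ be positive definite. Put $P=\sqrt\tau\,S^{1/2}BS^{1/2}$ and
\[D=\big(\tr P-n-\log\det P\big)+\Big(\tfrac12|\Xi|^2+\tfrac12|v|^2-\langle\Xi,Ov\rangle\Big).\]
Then $D\geq0$, and $D+\kappa(|\Xi|)Q_{B^{-1}}(\Xi)\geq\tau\big(\Gamma_x(Uv)-\epsilon\big)$.
\end{lemma}

\begin{proof}
The first bracket is nonnegative. The second equals $\frac12|\Xi-Ov|^2+\frac12(|v|^2-|Ov|^2)$, which is at least $\frac14|\Xi-Uv|^2$ by \eqref{polar}. We may assume that $D\leq\tau\sup\Gamma$. Then, uniformly as $\tau\to0$, we have $|\Xi-Uv|=o(1)$ and $P\leq1+o(1)$. The latter means that $B^{-1}\geq(1-o(1))\sqrt\tau\,S$. By the monotonicity of $Q$,
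\[\kappa(|\Xi|)Q_{B^{-1}}(\Xi)\geq(1-o(1))\,\tau\,\Gamma_x(\Xi)\geq\tau\big(\Gamma_x(Uv)-o(1)\big).\qedhere\]
\end{proof}

Fix a cutoff function $\zeta$ that equals $1$ near $0$ and is supported below the injectivity radius of $M$. For $y\in M$ and $\tau<\tau_0$, define
\[\chi_y(x)=(2\pi\tau)^{-n/2}e^{-d(x,y)^2/2\tau}\zeta(d(x,y))^2,\qquad v_y=-\sqrt\tau\,\nabla\log\chi_y,\]
\[H_y=\tfrac12|v_y|^2-\log\chi_y-n-\tfrac n2\log(2\pi\tau)+\log\int_M\chi_y.\]
Choose $K=K(\epsilon,\tau)$ so large that $\kappa\leq\kappa_K$ and $\log Z_K\geq\frac n2\log2\pi-\epsilon\tau$.

\begin{prop}\label{LSI}
For every $y\in M$,
\[\int w\chi_yH_y+2K\sqrt\tau\int\omega|\nabla\chi_y|\ \geq\ \tau\int w\chi_y\big(\Gamma_x(Uv_y)-2\epsilon\big).\]
\end{prop}

\begin{proof}
Lift the support of $\chi=\chi_y$ to a ball in $\widetilde M$, and write $v=v_y$. We may assume that $m=\int\chi w>0$. Let $\rho=\chi w/m$ and $e=2K\sqrt\tau\,m^{-1}\int\omega|\nabla\chi|$.

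Let $k$ be a smooth probability density on $\mathrm{Isom}(\HH)$ supported near the identity. Let $\E$ denote expectation when $x$ has density $\rho$ and, independently, the isometry $T$ has density $k$. The point $TF(x)$ has a smooth compactly supported density $\varrho$. Apply Proposition \ref{test} to $\varrho$. Let $\Xi$ and $B$ be the gradient and Hessian of $\phi\circ T$ at $F(x)$, and let $1_G$ indicate the event $TF(x)\in G$.

The function $\bar\phi=\int(\phi\circ T)\,k(T)\,dT$ is smooth, convex and $2K$-Lipschitz. Since the distributional Hessian of $\phi$ is nonnegative, $\nabla^2\bar\phi(F(x))$ is at least the average of $1_GB$ over $T$. Theorem \ref{thm:frame}(iii), applied to $\bar\phi$, gives
\[\E[1_G\tr P]\leq\E\langle\Xi,Ov\rangle+e,\]
with $P$ as in Lemma \ref{pointwise}. Outside $G$ we use $\frac12|v|^2-\langle\Xi,Ov\rangle\geq-2K^2$, and obtain
\[\tfrac12\E|v|^2+e\geq\E\Big[1_G\big(n+\log\det P-\tfrac12|\Xi|^2+D\big)\Big]-2K^2\delta.\]
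On $G$, Proposition \ref{test} and $\det S\geq\mu$ give
\[\log\det P-\tfrac12|\Xi|^2\geq\tfrac n2\log\tau+\log\mu(x)+\log\varrho(TF(x))+\log c.\]
Let $\beta=\E1_G\in[1-\delta,1]$. By Proposition \ref{test} and Lemma \ref{pointwise},
\begin{align*}
\E[1_G(\log c+D)]&\geq\beta\big(\log Z_K-\delta+\E[1_G(\Upsilon+D)]\big)\\
&\geq\beta\big(\log Z_K-\delta+\tau\,\E[1_G(\Gamma_x(Uv)-\epsilon)]\big).
\end{align*}
The random variables $\log\mu$, $\log\varrho(TF)$ and $\Gamma_x(Uv)$ are integrable and do not depend on $\delta$. Letting $\delta\to0$, we find
\begin{equation}\label{almost}
\tfrac12\E|v|^2+e\geq n+\tfrac n2\log(2\pi\tau)+\E\log\mu+\int\varrho\log\varrho+\tau\big(\E\,\Gamma_x(Uv)-2\epsilon\big).
\end{equation}

Now let $k$ concentrate at the identity. Then $\varrho$ converges weakly to the measure $F_*\rho$, and $\int\varrho\log\varrho$ is bounded above by \eqref{almost}. By lower semicontinuity of entropy, $F_*\rho$ has a density $\varrho_0$, and \eqref{almost} holds with $\varrho_0$ in place of $\varrho$. The area formula is valid for $F$ because $p>n$ \cite{MM73}. It shows that the image of $\{J(dF)=0\}$ is a null set, so this set carries no $\rho$-mass. It also shows that
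\[\varrho_0(F(x))\geq\frac{\rho(x)}{J(dF(x))}\geq\frac{\rho(x)}{\mu(x)}\qquad\text{for $\rho$-almost every }x.\]
Consequently
\[\E\log\mu+\int\varrho_0\log\varrho_0\geq\E\log\rho\geq\E\log\chi-\log\int\chi,\]
where the last step is Jensen's inequality $\int\chi w\log w\geq m\log(m/\int\chi)$. Insert this in \eqref{almost} and multiply by $m$.
\end{proof}

\subsection{The bound on the weight}

\begin{proof}[Proof of Theorem \ref{energy}]
We may assume that $\deg f\neq0$. Let $u>0$ be a smooth function on $M$. We multiply Proposition \ref{LSI} by $u(y)$ and integrate, first in $y$ and then in $x$.

In normal coordinates at $x$ the volume density is $1-\frac16\mathrm{Ric}(y,y)+O(|y|^3)$. Hence
\begin{align*}
\int u(y)\chi_y(x)\Big(\frac{d(x,y)^2}\tau-n\Big)dy&=\tau\Big(\Delta u-\frac{R_g}3u\Big)(x)+O(\tau^2),\\
\log\int\chi_y&=-\frac\tau6R_g(y)+O(\tau^2).
\end{align*}
Where $\zeta=1$ we have $H_y=d(x,y)^2/\tau-n+\log\int\chi_y$, and the remaining region contributes an exponentially small error. So
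\[\int u(y)\chi_y(x)H_y(x)\,dy=\tau\Big(\Delta u-\frac{R_g}2u\Big)(x)+O(\tau^2).\]
Where $\zeta=1$ we also have $v_y(x)=-\exp_x^{-1}(y)/\sqrt\tau$. Thus, as $y$ varies, $Uv_y(x)$ is asymptotically a standard Gaussian vector, and
\[\int u(y)\chi_y(x)\Gamma_x(Uv_y(x))\,dy=u(x)\int\Gamma_x\,d\gamma+O_\epsilon(\sqrt\tau).\]
These errors are uniform in $x$ and $\eta$. Using \eqref{meangain} and Theorem \ref{thm:frame}(ii), we arrive at
\[\int w\Big(\Delta u-\frac{R_g}2u\Big)\geq\frac{n(n-1)}2\int uw\min\{w^{\frac2{n-1}},2\}-C\epsilon-C_\epsilon\sqrt\tau-C_{\epsilon,\tau}\,\eta^{1/p}.\]
For $n\geq3$ and $w\geq0$ we have $w\big(\min\{w^{2/(n-1)},2\}-1\big)\geq\frac2{n-1}(w-1)$. This follows from convexity when $w^{2/(n-1)}\leq2$, and is clear otherwise. Since $R_g\geq-n(n-1)$,
\begin{equation}\label{linear}
\int w\,\Delta u\geq n\int u(w-1)-C\epsilon-C_\epsilon\sqrt\tau-C_{\epsilon,\tau}\,\eta^{1/p}.
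\end{equation}

By Theorem \ref{thm:frame}(ii), along a sequence $\eta\to0$ the weights $w$ converge weakly in $L^{n/(n-1)}$ to some $w_*\geq0$, and $\int\mu$ converges to some number $V$. Moreover
\begin{equation}\label{limit}
V\geq|\deg f|\Vol(N),\qquad\int w_*^{\frac n{n-1}}\leq V,\qquad nV\leq\int w_*\|df\|_1 .
\end{equation}
In \eqref{linear} let $\eta\to0$, then $\tau\to0$, then $\epsilon\to0$. We get $\int w_*(nu-\Delta u)\leq n\int u$. For any smooth $\psi>0$, the solution of $nu-\Delta u=\psi$ is positive and has $n\int u=\int\psi$. Hence $\int w_*\psi\leq\int\psi$ for all such $\psi$, which means that
\[w_*\leq1\quad\text{almost everywhere.}\]
The case $q=1$ now follows from \eqref{limit}. If $1<q\leq n$, the conjugate exponent satisfies $q'\geq\frac n{n-1}$, so $\int w_*^{q'}\leq V$. H\"older's inequality in \eqref{limit} gives $V\leq\int(\|df\|_1/n)^q$. The last assertion follows from $|df|^2\geq\|df\|_1^2/n$.
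\end{proof}

\section{Area comparison}\label{areas}

Both parts of Theorem \ref{main} follow from the case $q=1$ of Theorem \ref{energy}. For the first we apply it to the given map. For the second we have to build a map out of the hypersurfaces.

\subsection{Preimages of hyperplanes}

\begin{theorem}[identical to Theorem \ref{main}(A)]
If $R_g\geq-n(n-1)$, then every smooth map $f:M\to N$ satisfies $\Area(f)\geq|\deg f|$.
\end{theorem}

\begin{proof}
By Sard's theorem, $f$ is transverse to almost every hyperplane. Under $\nu$, the unit normals $\theta$ of the hyperplanes through a point are uniformly distributed. So the coarea formula turns \eqref{defarea} into
\[\Area(f)=\frac1{\Vol(N)}\int_M\frac1{|S^{n-1}|}\int_{S^{n-1}}|df^T\theta|\,d\theta\,dv_g.\]
With $S_f=(df\,df^T)^{1/2}$ we have $|df^T\theta|=|S_f\theta|\geq\langle S_f\theta,\theta\rangle$, and the mean of the last expression is $\|df\|_1/n$. Now apply Theorem \ref{energy}.
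\end{proof}

\subsection{Least area hypersurfaces}

\begin{theorem}[identical to Theorem \ref{main}(B)]
If $g$ is a metric on $N$ with $R_g\geq-n(n-1)$ and $(\Sigma_i)$ is equidistributed, then $\liminf A_g(\Sigma_i)/\Area_{g_0}(\Sigma_i)\geq1$.
\end{theorem}

\begin{proof}
We may assume that $\Sigma_i$ is two-sided. Indeed, passing to a double cover doubles the hyperbolic area and at most doubles $A_g$. Fix a small $\epsilon>0$, and take $i$ so large that the principal curvatures of $\Sigma_i$ are at most $\tanh\epsilon$ in absolute value. Let $\mathcal P_i$ be the locally finite family of lifts to $\HH$ of the components of $\Sigma_i$, counted with multiplicity, and let $a_i=\Area_{g_0}(\Sigma_i)/\Vol(N,g_0)$.

Each $P\in\mathcal P_i$ has no focal points, so its normal exponential map is a diffeomorphism onto $\HH$. Its signed distance function $s_P$ is therefore smooth. The eigenvalues of $\nabla^2s_P$ orthogonal to $\nabla s_P$ lie between $\tanh(s_P-\epsilon)$ and $\tanh(s_P+\epsilon)$. We note two facts.

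\vspace{6pt}
\noindent\textbf{Fact 1.} For each even $b\in C_c(\R)$, uniformly on $\HH$ as $i\to\infty$,
\[\frac1{a_i}\sum_{P\in\mathcal P_i}b(s_P)\,ds_P\otimes ds_P\ \longrightarrow\ \frac1n\Big(\int_\R b(s)\cosh^{n-1}s\,ds\Big)g_0.\]

\noindent\textit{Proof of Fact 1.} By equivariance and equicontinuity it suffices to work at one point $z$. Only $O(a_i)$ lifts meet a fixed ball around $z$, and in a larger ball each is $C^1$-close to a hyperplane. A continuous compactly supported function on the space of hyperplanes can be written as the integral, over the hyperplane, of a continuous compactly supported function of its tangent planes. So equidistribution shows that the sum converges to the corresponding integral against $\nu$. Under $\nu$, the distance to $z$ has density $2\cosh^{n-1}s$ on $[0,\infty)$, and the direction is uniform. This gives the stated limit.

\vspace{6pt}
\noindent\textbf{Fact 2.} There is an equivariant family of smooth functions $\beta_P:\HH\to[0,1]$ such that $\beta_P=1_{\{s_P>0\}}$ outside a bounded neighborhood of $P$, and
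\[\int_N\sum_{P\in\mathcal P_i}|d\beta_P|_g\,dv_g\leq A_g(\Sigma_i)+1.\]

\noindent\textit{Proof of Fact 2.} Let $\Sigma$ be a component of $\Sigma_i$. The cover of $N$ with group $\pi_1\Sigma$ is $\Sigma\times\R$. A competitor for $A_g(\Sigma)$ lifts to a cycle homologous to $\Sigma\times\{0\}$. This cycle is the boundary of an integer-valued function of bounded variation, equal to $0$ near one end and to $1$ near the other. The total variation of this function is at most the $g$-area of the competitor. Truncate it to $[0,1]$, smooth it, and lift it to $\HH$.

\vspace{6pt}
Choose a smooth function $\varphi$ that vanishes on $(-\infty,-\epsilon]$, such that $\varphi''\geq0$ is even, is supported in $[-\epsilon,\epsilon]$, and has integral $1$. Then $\varphi'(s)+\varphi'(-s)=1$. For $x,z\in\HH$ define
\[\mathcal B(x,z)=\sum_{P\in\mathcal P_i}\Big[(1-\beta_P(x))\,\varphi(s_P(z))+\beta_P(x)\,\varphi(-s_P(z))\Big].\]
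The term of $P$ vanishes when $x$ and $z$ are far from $P$ on the same side, so the sum is locally finite. Differentiating in $z$ with respect to $g_0$,
\begin{align*}
\nabla_z\mathcal B&=\sum_P\big(\varphi'(s_P)-\beta_P(x)\big)\nabla s_P,\\
\nabla_z^2\mathcal B&=\sum_P\Big[\varphi''(s_P)\,ds_P\otimes ds_P+\big(\varphi'(s_P)-\beta_P(x)\big)\nabla^2s_P\Big].
\end{align*}
The last term is nonnegative when $|s_P|\geq\epsilon$, whatever the value of $\beta_P(x)\in[0,1]$. Otherwise it is at least $-2\epsilon g_0$, and by Fact 1 this happens for at most $C\epsilon a_i$ lifts. Applying Fact 1 to the first term as well, we get, for large $i$,
\[\nabla_z^2\mathcal B\geq(1-\epsilon)\frac{a_i}n\,g_0.\]

Hence $\mathcal B(x,\cdot)$ has a unique minimum $f(x)$, which depends smoothly on $x$. The map $f$ is equivariant, so it descends to a map $(N,g)\to(N,g_0)$ of degree one. Differentiating $\nabla_z\mathcal B(x,f(x))=0$ gives
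\[df=(\nabla_z^2\mathcal B)^{-1}\sum_P\nabla s_P\otimes d\beta_P,\qquad\text{so}\qquad\|df\|_1\leq\frac n{(1-\epsilon)a_i}\sum_P|d\beta_P|_g.\]
Theorem \ref{energy} and Fact 2 now show that
\[(1-\epsilon)\Area_{g_0}(\Sigma_i)\leq A_g(\Sigma_i)+1.\]
The areas of an equidistributed sequence tend to infinity. Letting $i\to\infty$ and then $\epsilon\to0$ finishes the proof.
\end{proof}

\end{document}
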